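\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Int}{\operatorname{int}}
\newtheorem*{main}{Main Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\begin{document}

\title{Symplectic fillings of contact hypersurfaces\\ in subcritical Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a simply connected, Stein-fillable hypersurface of contact type in $\R^{2n}$, $n\geq 3$, or in any subcritical Stein manifold of that dimension, has only one symplectically aspherical filling up to diffeomorphism. Simple connectivity cannot be dropped: we construct Stein-fillable hypersurfaces in $\R^{2n}$ with fundamental group $\Z$ whose exact fillings have arbitrarily many different cohomology rings.
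\end{abstract}

\section{Introduction}\label{intro}

Let $(M,\xi)$ be a closed connected contact manifold of dimension $2n-1$. A \emph{filling} of $(M,\xi)$ is a compact connected symplectic manifold $(X,\omega)$ with $\partial X=M$, such that near $M$ there is an outward pointing Liouville vector field $Y$ with
\[
\xi=\ker\big(\omega(Y,\cdot)|_{TM}\big).
\]
The filling is \emph{exact} if $Y$ extends to a Liouville field on $X$, and \emph{aspherical} if $\omega$ vanishes on $\pi_2(X)$. Stein fillings are exact, and exact fillings are aspherical. A hypersurface in a symplectic manifold is of \emph{contact type} if it is transversal to a Liouville field defined near it, and of \emph{restricted} contact type if that field is defined everywhere. A Stein manifold of real dimension $2n$ is \emph{subcritical} if it is built from handles of index less than $n$.

A basic problem is to decide how much of $X$ is remembered by $(M,\xi)$. Eliashberg, Floer and McDuff \cite{Mc} proved that every aspherical filling of the standard sphere is diffeomorphic to a ball. Yau \cite{Y} showed that, when $c_1$ vanishes, the homology of a subcritical Stein domain can be read off from the cylindrical contact homology of its boundary. Barth, Geiges and Zehmisch \cite{BGZ} proved that a simply connected subcritical Stein domain is the only aspherical filling of its boundary up to diffeomorphism, and Zhou \cite{Z2} extended this to products $V\times D^2$ with $V$ a Liouville domain. Uniqueness is also known for some unit cotangent bundles (see for example \cite{BGM}, \cite{GKZ}) and, among fillings with $c_1=0$, for certain flexible domains (\cite{Z1}, \cite{Z3}). In general it fails: Lazarev \cite{L} found contact manifolds with many Stein fillings in all dimensions $\geq 5$.

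These uniqueness theorems concern boundaries of a very special form. Oancea and Viterbo \cite{OV} took up the same problem for the much larger class of \emph{all} contact type hypersurfaces in $\R^{2n}$ and in subcritical Stein manifolds. Nothing is assumed here about the Reeb flow, and the enclosed domain need not be a product, or flexible (compare \cite{MS}). For hypersurfaces in $\R^{2n}$ they proved, under mild conditions, that all aspherical fillings have the same Betti numbers. As far as we know, it has remained open whether the cohomology ring, the homotopy type or the diffeomorphism type is determined.

In this paper we answer these questions for Stein-fillable hypersurfaces.

\begin{main}
Let $(M,\xi)$ be a closed, simply connected hypersurface of contact type in $\R^{2n}$, $n\geq 3$, or in any subcritical Stein manifold of dimension $2n$. Suppose that $(M,\xi)$ has a Stein filling $X$. Then every aspherical filling of $(M,\xi)$ is diffeomorphic to $X$, by a diffeomorphism which preserves the homotopy class of the almost complex structure.
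\end{main}

The filling $X$ may have critical handles, and it need not be the domain enclosed by $M$. When $n=3$, or more generally when $M$ is $c$--connected with $3c\geq 2n-3$, no Stein filling is needed: the aspherical filling is always unique. The theorem applies in particular to every simply connected, rationally convex, strictly pseudoconvex domain in $\C^n$.

Our second result shows that the Main Theorem fails badly without simple connectivity, and that the diffeomorphism cannot in general fix the boundary.

\begin{theo}\label{examples}
Let $n\geq 3$.

{\rm (I)} For every $k\geq 1$ there is a closed Stein-fillable hypersurface $M\subset\R^{2n}$ of restricted contact type, with $\pi_1(M)=\Z$, which has exact fillings $X_0,\dots,X_k$ with pairwise non-isomorphic rational cohomology rings.

{\rm (II)} There is a closed, simply connected, Stein-fillable hypersurface $M\subset\R^{2n}$ of restricted contact type, with two exact fillings $X$ and $X'$, such that some class in $H_{n-1}(M)$ vanishes in $X$ and has infinite order in $X'$.
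\end{theo}

Part (II) also explains why a different argument is needed for the Main Theorem. In \cite{Z1} and \cite{Z2} the map $H^*(X)\to H^*(M)$ is shown to be independent of the filling, and for hypersurfaces this is false. What the fillings do have in common is the \emph{outside} of $M$. We show that the homology classes of $M$ which die on the outside are carried by a single finite complex, and that every filling is a thickening of this complex. Holomorphic curves enter only through the theorem of \cite{BGZ}. We make no claim about the symplectomorphism type of the fillings, which we cannot determine even for the standard sphere.

The paper is organized as follows. Section \ref{prelim} collects the results we quote. In Section \ref{spine} we construct the common complex, and in Section \ref{diffeo} we thicken it and prove the Main Theorem. Section \ref{annulus} describes a Lagrangian annulus in the ball with one standard and one loose boundary component. It yields two Lagrangian discs with the same boundary, in different homology classes, inside a domain in $\C^n$. In Section \ref{find} we remove these discs and prove Theorem \ref{examples}.

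\section{Fillings and cobordisms}\label{prelim}

Throughout the paper $n\geq 3$, and homology has integer coefficients unless others are shown. We do not distinguish between Stein and Weinstein domains \cite{CE1}. An \emph{exact cobordism} from $M$ to $M_+$ is a compact connected symplectic manifold $Z$ with $\partial Z=M\sqcup M_+$, together with a Liouville field which points inward along $M$ and outward along $M_+$ and induces the given contact structures.

\begin{defn}
A contact manifold $(M,\xi)$ is \emph{subcritically dominated} if there is an exact cobordism from $M$ to the boundary of a subcritical Stein domain.
\end{defn}

\begin{lem}\label{dominated}
A closed, simply connected hypersurface $M$ of contact type in a subcritical Stein manifold is subcritically dominated.
\end{lem}

\begin{proof}
Take a subcritical Stein domain $(W,\lambda)$ with $M$ in its interior. Since $H_{2n-1}(W;\Z/2)=0$, the hypersurface $M$ bounds a compact region $\Omega\subset \Int W$. Let $\alpha$ be the primitive of $d\lambda$ near $M$ dual to a transversal Liouville field. As $H^1(M;\R)=0$, we have $\alpha=\lambda+dh$ near $M$, where $h$ may be taken to vanish near $\partial W$. By Stokes' theorem $\alpha\wedge(d\alpha)^{n-1}$ has positive integral over $\partial\Omega$, so the Liouville field points out of $\Omega$. Hence $(W\setminus\Int\Omega,\lambda+dh)$ is the required cobordism.
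\end{proof}

A subcritical Stein domain is deformation equivalent to a product $V\times D^2$ with rounded corners, where $V$ is a Stein domain \cite{C}. We identify $V$ with $V\times\{1\}\subset\partial(V\times D^2)$. The following is contained in Theorem 1.2 of \cite{BGZ}; see also Theorems 1.1 and 1.2 of \cite{Z2}.

\begin{theo}[Barth--Geiges--Zehmisch]\label{BGZ}
Let $V\times D^2$ be a simply connected subcritical Stein domain of dimension $2n\geq 6$, and let $W'$ be an aspherical filling of its boundary. Then $W'$ is simply connected, and the inclusion $V\to W'$ induces an isomorphism on homology.
\end{theo}

We also need the Embedding Theorem of \cite{W}.

\begin{theo}[Wall]\label{Wall}
Let $K$ be a finite connected complex of dimension $d$, and let $P$ be a smooth manifold of dimension $m\geq d+3$. Let $\sigma\colon K\to P$ be a $(2d-m+1)$--connected map. Then there is a compact $m$--dimensional submanifold $N\subset P$, with connected boundary and $\pi_1(\partial N)\cong\pi_1(N)$, and a homotopy equivalence $K\to N$ which is homotopic to $\sigma$ in $P$.
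\end{theo}

The remaining results are used only for Theorem \ref{examples}. A Legendrian is \emph{loose} if it has a loose chart in the sense of Murphy \cite{Mu}. An example is a Legendrian which contains the product of a zigzag in $J^1(\R)$ with the zero section of $T^*\Sigma$, inside $J^1(\R)\times T^*\Sigma$, where $\Sigma$ is closed and $\dim\Sigma\geq 1$. A link is loose if each component has a loose chart disjoint from the other components.

\begin{theo}[Murphy \cite{Mu}, see also Chapter 7 of \cite{CE1}]\label{Murphy}
In a contact manifold of dimension at least $5$, a formal Legendrian embedding is formally isotopic, within any neighborhood of its image, to a loose Legendrian embedding. Two loose links which are formally isotopic are Legendrian isotopic.
\end{theo}

We say that a Liouville domain \emph{embeds in $\C^n$} if it has an exact symplectic embedding into $\C^n$. Since embeddings can be rescaled, this property depends only on the Liouville homotopy class of the domain.

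Let $B\subset\C^n$ be the unit ball. A \emph{cap} for a parametrized Legendrian sphere in $\partial B$ is an immersed Lagrangian disc in $\C^n\setminus\Int B$ with this boundary, which is radial near the boundary and has only transversal double points. For an immersed $n$--manifold $F$ we write $I(F)$ for the algebraic number of double points. It is an integer if $n$ is even and an integer mod $2$ if $n$ is odd.

\begin{theo}[Eliashberg--Murphy]\label{caps}
Let $\Lambda_0\subset\partial B$ be a loose Legendrian sphere which has a cap $\Delta$ with $I(\Delta)=0$. Then $\Lambda_0$ has an embedded cap, and the domain obtained by attaching a Weinstein handle to $B$ along $\Lambda_0$ embeds in $\C^n$.
\end{theo}

This is Theorem 2.3 of \cite{EM}, applied in $\C^n\setminus\{0\}$, followed by Lemma 3.1 of \cite{EM}. The condition of infinite Gromov width, which is required there for $n=3$, holds because $\Delta$ is bounded.

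\section{A common spine}\label{spine}

In this section and the next, $(M,\xi)$ is simply connected and subcritically dominated. Fix an exact cobordism $Z$ from $M$ to $\partial(V\times D^2)$. Weinstein $2$--handles are subcritical because $n\geq 3$. Attaching such handles to $V\times D^2$, and the same handles to the convex end of $Z$, we may assume that $V\times D^2$ is simply connected. Define
\[
Q:=Z\cup_V\operatorname{Cone}(V),
\]
and let $q\colon M\to Q$ be the inclusion. Neither $Q$ nor $q$ involves a filling of $M$.

The first lemma is an integral form of the gluing argument of Oancea and Viterbo \cite{OV}.

\begin{lem}\label{split}
Let $X$ be an aspherical filling of $(M,\xi)$, and let $i\colon M\to X$ be the inclusion. Then $X$ and $Q$ are simply connected,
\begin{equation}\label{MV}
(i_*,q_*)\colon\tilde H_*(M)\longrightarrow\tilde H_*(X)\oplus\tilde H_*(Q)
\end{equation}
is an isomorphism, and for all $j$
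\begin{equation}\label{dual}
H^j(X)\cong\tilde H_{2n-1-j}(Q).
\end{equation}
\end{lem}

\begin{proof}
After rescaling $X$ and inserting a piece of the symplectization of $M$, we can form the filling $W'=X\cup_M Z$ of $\partial(V\times D^2)$. We check that it is aspherical. Make a map $S^2\to W'$ transversal to $M$ and cut $S^2$ along the preimage of $M$. Each cutting circle bounds a singular disc in $M$. Gluing this disc to both sides of the cut gives spheres in $X$ and spheres in $Z$ with the same total area as before. All of them have area zero.

Theorem \ref{BGZ} therefore applies to $W'$. By van Kampen's theorem $1=\pi_1(W')=\pi_1(X)*\pi_1(Z)$, so $X$, $Z$ and $Q$ are simply connected. Moreover
\[
X\cup_M Q=W'\cup_V\operatorname{Cone}(V)
\]
has the homology of a point. Its Mayer--Vietoris sequence gives (\ref{MV}). Lefschetz duality and excision give
\[
H^j(X)\cong H_{2n-j}(X,M)\cong H_{2n-j}(X\cup_M Q,Q)\cong\tilde H_{2n-1-j}(Q).\qedhere
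\]
\end{proof}

Assume from now on that $(M,\xi)$ has an aspherical filling $X$. Let $d$ be the largest integer with $H^d(X)\neq 0$. By (\ref{dual}) it does not depend on $X$. Since $X$ is simply connected, it is homotopy equivalent to a finite complex of dimension $d$.

Let $c\geq 1$ be an integer such that $M$ is $c$--connected. By (\ref{MV}) and the Hurewicz theorem, $X$ and $Q$ are $c$--connected. Then (\ref{dual}) gives
\begin{equation}\label{bounds}
d\leq 2n-2-c,\qquad\tilde H_j(Q)=0\ \text{ for }\ j\leq 2n-2-d .
\end{equation}

By (\ref{MV}), the subgroup $\ker q_*\subset\tilde H_*(M)$ maps isomorphically onto the reduced homology of \emph{every} aspherical filling. We now realize this subgroup by a space.

\begin{prop}\label{section}
Suppose that
\begin{equation}\label{range}
2d\leq 2n+c-1 .
\end{equation}
Then there is a finite $d$--dimensional complex $K$ and a map $\sigma\colon K\to M$ with the following property. For every aspherical filling $X'$ of $(M,\xi)$, the composition of $\sigma$ with the inclusion $i'\colon M\to X'$ is a homotopy equivalence.
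\end{prop}

\begin{proof}
Choose one aspherical filling $X$ and a homotopy equivalence $f\colon K\to X$ with $K$ finite of dimension $d$. Consider
\[
(i,q)\colon M\longrightarrow X\times Q .
\]
There is a splitting
\[
\tilde H_*(X\times Q)\cong\tilde H_*(X)\oplus\tilde H_*(Q)\oplus\tilde H_*(X\wedge Q),
\]
whose first two components are induced by the projections. By (\ref{MV}), the map $(i,q)$ is injective on homology, with cokernel isomorphic to $\tilde H_*(X\wedge Q)$.

The reduced homology of $X$ lies in degrees $\geq c+1$. By (\ref{bounds}), that of $Q$ lies in degrees $\geq 2n-1-d$. By the K\"unneth theorem $\tilde H_j(X\wedge Q)=0$ for
\[
j\leq e:=2n+c-1-d .
\]
So the relative homology of the map $(i,q)$ vanishes in degrees $\leq e$. Both spaces are simply connected, hence $(i,q)$ is $e$--connected by the relative Hurewicz theorem.

Condition (\ref{range}) says that $\dim K\leq e$. Therefore the map $(f,\mathrm{const})\colon K\to X\times Q$ lifts to $M$ up to homotopy. That is, there is $\sigma\colon K\to M$ with
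\[
i\circ\sigma\simeq f,\qquad q\circ\sigma\simeq\mathrm{const}.
\]
By (\ref{MV}), $\sigma_*$ is an isomorphism from $\tilde H_*(K)$ onto $\ker q_*$.

Now let $X'$ be any aspherical filling. Lemma \ref{split}, applied to $X'$, shows that $i'_*$ maps $\ker q_*$ isomorphically onto $\tilde H_*(X')$. Thus $i'\circ\sigma$ is a homology isomorphism between simply connected complexes, and so a homotopy equivalence.
\end{proof}

\section{$X\cong X'$}\label{diffeo}

We keep the notation of the previous section.

\begin{theo}\label{unique}
Let $(M,\xi)$ be $c$--connected, $c\geq 1$, and subcritically dominated. Suppose that it has an aspherical filling and that (\ref{range}) holds. Then any two aspherical fillings of $(M,\xi)$ are diffeomorphic, by a diffeomorphism which preserves the homotopy class of the almost complex structure.
\end{theo}

\begin{proof}
Regard the map $\sigma$ of Proposition \ref{section} as a map into the $2n$--manifold $P=M\times(0,1)$. Both $K$ and $P$ are $c$--connected, so $\sigma$ is $c$--connected. We have $2d-2n+1\leq c$ by (\ref{range}), and $d\leq 2n-3$ by (\ref{bounds}). Theorem \ref{Wall} gives a compact codimension $0$ submanifold $N\subset P$, with $N$ and $\partial N$ simply connected, such that $\sigma$ is homotopic to a homotopy equivalence $K\to N$.

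Let $X'$ be any aspherical filling, and identify $P$ with the interior of a collar of its boundary. By Proposition \ref{section} the inclusion $N\to X'$ is a homotopy equivalence. Put $E=X'\setminus\Int N$. By van Kampen's theorem $E$ is simply connected, and by excision
\[
H_*(E,\partial N)\cong H_*(X',N)=0 .
\]
So $E$ is a simply connected $h$--cobordism between $\partial N$ and $M$, of dimension $2n\geq 6$. By Smale's $h$--cobordism theorem it is a product. Hence
\[
X'\cong N\cup(\partial N\times[0,1]),
\]
by a diffeomorphism which is the identity on $N$. The right hand side does not depend on $X'$.

On $P$, the almost complex structure of any filling is homotopic to the one given by $\xi\oplus\C$. Since $X'$ deformation retracts onto $N\subset P$, the last assertion follows.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Lemma \ref{dominated}, $(M,\xi)$ is subcritically dominated. A Stein filling is aspherical and has no cohomology above degree $n$, so $d\leq n$. This is (\ref{range}) with $c=1$, and Theorem \ref{unique} applies.
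\end{proof}

We record three consequences. The first needs no Stein filling.

\begin{cor}
Let $M$ be a closed $c$--connected hypersurface of contact type in a subcritical Stein manifold of dimension $2n\geq 6$, with $3c\geq 2n-3$. Then every aspherical filling of $M$ is diffeomorphic to the domain enclosed by $M$. In particular this holds for every simply connected closed hypersurface of contact type in $\R^6$.
\end{cor}

\begin{proof}
The enclosed domain is an exact filling. By (\ref{bounds}), $2d\leq 4n-4-2c\leq 2n+c-1$.
\end{proof}

\begin{cor}
Let $X\subset\C^n$ be a compact, simply connected, strictly pseudoconvex domain which is rationally convex. Then every aspherical filling of $\partial X$ is diffeomorphic to $X$.
\end{cor}

\begin{proof}
By the criterion of Duval--Sibony and Nemirovski (see \cite{CE2}), $X$ has a strictly plurisubharmonic defining function whose K\"ahler form extends to a K\"ahler form on $\C^n$, equal to a multiple of the standard form outside a compact set. By Moser's argument $\partial X$ embeds in $\R^{2n}$ as a hypersurface of contact type.
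\end{proof}

Yau \cite{Y} uses a Stein filling $X$ of $M$ to define the \emph{stabilization} $\partial(X\times D^2)$. For our hypersurfaces it depends on $(M,\xi)$ alone.

\begin{cor}
Let $X$ and $X'$ be Stein fillings of a manifold $(M,\xi)$ as in the Main Theorem. Then $X\times D^2$ and $X'\times D^2$ are Stein deformation equivalent.
\end{cor}

\begin{proof}
They are subcritical, and they are diffeomorphic compatibly with their almost complex structures. Apply the uniqueness theorem for subcritical Stein structures (Chapters 14 and 15 of \cite{CE1}).
\end{proof}

\section{A Lagrangian annulus}\label{annulus}

We now turn to Theorem \ref{examples}. Let $D=B\cap\R^n$, and let $\Lambda=\partial D$ be the standard Legendrian unknot. We write $\lk$ for the linking number of $(n-1)$--cycles in $\partial B$.

\begin{lem}\label{ann}
There is an embedded Lagrangian $A\cong S^{n-1}\times[0,1]$ in $B$, radial near $\partial B$, with Legendrian boundary $\Lambda\sqcup\Lambda_0$, such that

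{\rm (i)} $\Lambda_0$, taken by itself, is loose in $\partial B$;

{\rm (ii)} $\lk(\Lambda,\Lambda_0)=0$.
\end{lem}

The link is a higher dimensional version of the twisted $2$--copy of a Legendrian knot (see \cite{DET}). Multiplying a planar front by a closed manifold, as we do below, is a form of front spinning \cite{Go}.

\begin{proof}
Put $S=S^{n-1}$. We work in $J^1(S)$, with coordinates $(q,p,z)$. Identify its symplectization with $T^*(S\times\R_+)$, in such a way that the cylinder over the Legendrian with front $z=g(q)$ is the graph of $d(tg)$, $t\in\R_+$.

Let $U\subset S$ be a compact domain with nonempty smooth boundary $\Sigma$, to be chosen at the end. Take a collar $\Sigma\times(-3,3)$, with second coordinate $x$, in which $U=\{x\geq 0\}$. Choose $\varphi\colon S\to\R$ which depends only on $x$ in the collar, is negative on $\Sigma\times(-1,1)$, vanishes transversally along $\Sigma\times\{\pm1\}$, and is positive elsewhere.

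\medskip
\emph{Step 1. A filling of the front $z=\pm\varphi^{3/2}$.}
Choose a smooth $\rho\colon\R_+\to[0,\infty)$ with $\rho'<0$ on $(0,1)$, with $\rho=0$ on $[1,\infty)$, and with $\rho(t)>\max\varphi$ for small $t$. Map the manifold
\[
L=\{(q,t,\eta)\in S\times\R_+\times\R\mid\eta^2=\varphi(q)-\rho(t)\}
\]
to $T^*(S\times\R_+)$ as the graph of
\[
d(t\eta^3)=\eta^3\,dt+\tfrac32\,t\eta\,(d\varphi-\rho'\,dt).
\]
The coefficient of $dt$ has the sign of $\eta$, so the map is injective. It is an immersion because $d\varphi-\rho'dt\neq 0$ where $\eta=0$. Thus $L$ is an embedded Lagrangian, and for $t\geq 1$ it is the cylinder over the Legendrian with front $z=\pm\varphi^{3/2}$. The part $t\leq 2$ is diffeomorphic to $\{\eta^2\leq\varphi(q)\}$, which is an interval bundle over $\{\varphi\geq 0\}$ with rounded corners.

\medskip
\emph{Step 2. A half twisted band along $\Sigma$.}
Over the collar, this front is the product of $\Sigma$ with a front in the $(x,z)$--plane. The planar front has a right cusp at $x=-1$, whose upper and lower branches $a^+$ and $a^-$ run to the left. It has a left cusp at $x=1$, whose upper and lower branches $b^+$ and $b^-$ run to the right. We change it in $|x|<2$ by two moves.

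First make a Legendrian Reidemeister I move on $a^-$, creating a small swallowtail which hangs below it. Travelling along $a^-$ from the left, we now meet the new crossing, a new right cusp $c_r$, a new left cusp $c_l$, the crossing again, and then the old cusp. Next move $c_r$ so that it faces the cusp between $b^+$ and $b^-$, and make a saddle move. This replaces the two facing cusps by two disjoint strands, joining the upper branch at $c_r$ to $b^+$ and the lower branch to $b^-$.

The resulting front has two strands, which cross exactly once. One runs from $a^-$ to $b^+$ and has no cusps. The other runs from $a^+$, through the old cusp and $c_l$, to $b^-$. It is a zigzag.

A Legendrian isotopy and a saddle move are realized by embedded Lagrangian cobordisms, from the old front to the new one, which are cylindrical outside $|x|<2$ (\cite{EHK}, \cite{BST}). Multiply them by the zero section of $T^*\Sigma$, extend them cylindrically over the rest of $S$, and stack them on $L$. Call the resulting Lagrangian $A$.

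The saddle attaches the product of $\Sigma$ with a band, joining the interval fibres over $x=-1$ to those over $x=1$. So $A$ is an interval bundle over $S$. Since $S$ is simply connected, $A\cong S\times[0,1]$.

The front of one boundary component is the graph of a smooth function on $S$. Subtracting this function is a contactomorphism of $J^1(S)$, so we may assume that this component is the zero section. The other component $\Lambda_0$ contains the product of a zigzag with $\Sigma$, so it is loose.

Shrink $(p,z)$, and identify a neighborhood of the zero section with a neighborhood of $\Lambda$ in $\partial B$. The symplectization of $\partial B$ is $\C^n\setminus\{0\}$. After a dilation, $A$ becomes a Lagrangian in $B$ with boundary $\Lambda\sqcup\Lambda_0$, and (i) holds.

\medskip
\emph{Step 3. The choice of $U$.}
Orient $\Lambda_0$ by its projection to $S$. Outside the collar, $\Lambda_0$ lies in $\{z<0\}$ over $U$ and in $\{z>0\}$ over $S\setminus U$. The zigzag passes through $z=0$ just once, with $p\neq0$. Hence $\Lambda_0$ is homotopic, in the complement of the zero section, to a section $(p,z)$ of $T^*S\oplus\R$ such that $\{z\leq0\}=U$ and $p=\pm dx$ along $\Sigma$. The sign is fixed by the planar picture.

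Translate this section in the positive $z$--direction until it lies in $\{z>0\}$, where it is homotopic to the Reeb push-off $\Lambda^+$ of $\Lambda$. It crosses the zero section at the zeros of $p$ in $U$. By the Poincar\'e--Hopf theorem,
\[
\lk(\Lambda,\Lambda_0)=\lk(\Lambda,\Lambda^+)+\epsilon\,\chi(U),
\]
where $\epsilon=\pm1$ does not depend on $U$. As $\dim S\geq 2$, every integer occurs as $\chi(U)$: take a union of disjoint discs, or a neighborhood of a wedge of circles. So $U$ can be chosen to satisfy (ii).
\end{proof}

Parametrize $\Lambda_0$ using a diffeomorphism $A\cong\Lambda\times[0,1]$ which is the identity on $\Lambda$. Let $W$ be the Stein domain obtained by attaching a handle to $B$ along $\Lambda_0$.

\begin{lem}\label{embeds}
The domain $W$ embeds in $\C^n$.
\end{lem}

\begin{proof}
Fix a trivialization of $TS^n\otimes\C$. The differential of a Lagrangian immersion $S^n\to\C^n$ is then a map $S^n\to GL_n(\C)$. If such a map is given on a disc in $S^n$, it extends to $S^n$ in any prescribed homotopy class. Also, $\Lambda$ and $\Lambda_0$ are null-homotopic in $\C^n\setminus\Int B$. We use the relative $h$--principle of Gromov and Lees for Lagrangian immersions of $D^n$ (see \cite{EMi}). It has no cohomological obstruction, because $H^2(D^n,\partial D^n;\R)=0$.

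Applied to the disc $D$, this gives a cap $\Delta$ for $\Lambda$. Applied to the disc $\Delta\cup A$, it gives a cap $\Delta_0$ for $\Lambda_0$ such that the immersed spheres
\[
F=\Delta\cup D\qquad\text{and}\qquad F'=\Delta\cup A\cup\Delta_0
\]
have homotopic differentials. They are then regularly homotopic, so $I(F)=I(F')$.

Both $D$ and $A$ are embedded and lie in $B$, while the caps lie outside $B$. Hence
\[
I(F)=I(\Delta),\qquad I(F')=I(\Delta)+I(\Delta_0)+\Delta\cdot\Delta_0 .
\]
Finally $\Delta\cdot\Delta_0=\pm\lk(\Lambda,\Lambda_0)=0$. So $I(\Delta_0)=0$, and Theorem \ref{caps} applies.
\end{proof}

We take the handle so thin that $\Lambda\subset\partial W$. Then $W$ contains two embedded Lagrangian discs with the same parametrized boundary $\Lambda$, namely
\[
D\qquad\text{and}\qquad D':=A\cup(\text{core of the handle}).
\]
Let $s$ generate $H_n(W)\cong\Z$. The cycle $D'-D$ runs once over the handle, so it represents $\pm s$. We have $D\cdot s=\pm\lk(\Lambda,\Lambda_0)=0$, and $s\cdot s=0$ by Lemma \ref{embeds}. Thus
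\begin{equation}\label{zero}
D\cdot s=D'\cdot s=0 .
\end{equation}

\section{Finding different fillings}\label{find}

Removing a Lagrangian disc from a Liouville domain performs contact $(+1)$--surgery on the boundary, so two discs with the same boundary give two fillings of one contact manifold. This idea is well known in dimension four (see \cite{CET}). We include the argument in the form we need.

\begin{lem}\label{carve}
Let $(\Omega,\lambda)$ be a Liouville domain of dimension $2n$. Let $\mathcal D\subset\Omega$ be a disjoint union of properly embedded Lagrangian discs, tangent to the Liouville field near their Legendrian boundary. Then the complement $\Omega_{\mathcal D}$ of a thin tubular neighborhood of $\mathcal D$ is a Liouville domain for a form $\lambda+dh$, where $h$ is a function on $\Omega$. Its contact boundary depends only on the parametrized Legendrian $\partial\mathcal D\subset\partial\Omega$.
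\end{lem}

\begin{proof}
It suffices to treat one disc. On $T^*\R^n$ the form $\lambda_0=2q\,dp+p\,dq$ has Liouville field $2q\,\partial_q-p\,\partial_p$. The sphere $\{|q|=1,\ p=0\}$ is Legendrian in the hypersurface $\{|q|=1\}$. Identify a neighborhood of this sphere, by a strict contactomorphism, with a neighborhood of $\partial\mathcal D$ in $\partial\Omega$. This choice uses only the parametrized boundary.

Extend the identification inward by the Liouville flows. Then extend it, by Weinstein's neighborhood theorem, to a symplectomorphism between neighborhoods of $\{|q|\leq1,\ p=0\}$ and $\mathcal D$. Near $\mathcal D$ we have $\lambda_0-\lambda=dh$, with $h=0$ near $\partial\Omega$. Cut off $h$ outside a smaller neighborhood of $\mathcal D$.

For small $\varepsilon$, the Liouville field of $\lambda+dh$ points out of $\Omega\setminus\{|p|<\varepsilon\}$ along both boundary faces. Round the corner. Near the resulting boundary the form is $\lambda$ or $\lambda_0$, and these are glued by the chosen identification.
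\end{proof}

For the standard disc $D$, the domain $B_D$ is Liouville homotopic to the subcritical Stein domain consisting of a ball and one $(n-1)$--handle. Indeed $D$ is the cocore of a cancelling $n$--handle.

\begin{proof}[Proof of Theorem \ref{examples} (II)]
Put $X=W_D$ and $X'=W_{D'}$. By Lemma \ref{carve} they are exact fillings of the same contact manifold $M$. By Lemma \ref{embeds}, $M$ is a hypersurface of restricted contact type in $\R^{2n}$. The domain $X$ is obtained from $B_D$ by attaching a handle along $\Lambda_0$, so $M$ is Stein-fillable and simply connected.

There is an exact sequence
\[
H_n(W)\xrightarrow{\ \cdot D'\ }\Z\longrightarrow H_{n-1}(X')\longrightarrow 0,
\]
where $\Z$ is generated by a meridian of $D'$. By (\ref{zero}) this meridian has infinite order in $H_{n-1}(X')$.

The belt sphere of the handle lies in $M$ and bounds the cocore. The cocore misses $D$, and it meets $D'$ transversally in one point. So the belt sphere is null-homologous in $X$, and it is homologous to a meridian in $X'$.
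\end{proof}

\begin{rem}
The Main Theorem applies to this $M$, so $X$ and $X'$ are diffeomorphic. But not even a continuous map $X\to X'$ restricts to the identity on $M$. By Theorem 1.1 of \cite{Z2}, $M$ is not of the form $\partial(V\times D^2)$ for any Liouville domain $V$.
\end{rem}

For Part (I) we add handles which link $\Lambda_0$ in the universal cover, but not in the domain itself.

Let $E\cong S^1\times D^{2n-1}$ be the boundary connected sum of a ball with one $1$--handle and $2k$ further copies of $B$. In the first $k$ copies place copies $\Lambda^j$, $\Lambda_0^j$, $D^j$, $A^j$ of the objects of Lemma \ref{ann}, $j=1,\dots,k$. In the other $k$ copies place copies $\Theta^j$ of $\Lambda_0$. The sums are formed away from all these objects and from the loose charts. Let $R=\Z[\pi_1(E)]=\Z[t^{\pm1}]$. Disjoint null-homotopic $(n-1)$--spheres in $\partial E$ have a linking number $\lk_R\in R$, computed in the universal cover and defined up to units.

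Form the smooth ambient connected sum of $\Theta^j$ with two small, oppositely oriented meridian spheres of $\Lambda_0^j$, along arcs which differ by the generator $t$. Choose the arcs disjoint from one another, from the other spheres, and from the loose charts of the $\Lambda_0^i$. The result is smoothly isotopic to $\Theta^j$ in $\partial E$, so it inherits a formal Legendrian structure. By Theorem \ref{Murphy} we can replace it, inside a small neighborhood, by a loose Legendrian sphere $\Gamma^j$. The link formed by all the $\Lambda_0^j$ and $\Gamma^j$ is then loose, and up to units
\begin{equation}\label{linking}
\lk_R(\Lambda^i,\Gamma^j)=0,\qquad\lk_R(\Lambda_0^i,\Gamma^j)=(1-t)\,\delta_{ij}.
\end{equation}
Let $W_k$ be the Stein domain obtained from $E$ by attaching handles along all the $\Lambda_0^j$ and $\Gamma^j$.

\begin{lem}\label{embedsk}
The domain $W_k$ embeds in $\C^n$.
\end{lem}

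\begin{proof}
Attach a Weinstein $2$--handle which cancels the $1$--handle of $E$. By general position its attaching circle misses the link, as well as the isotopies from $\Gamma^j$ to $\Theta^j$. So $W_k$ is a subdomain of a ball with $2k$ handles attached along a loose link in $S^{2n-1}$.

Setting $t=1$ in (\ref{linking}), and noting that the spheres $\Gamma^j$ do not link each other, we see that all linking numbers of this link vanish. For $n\geq3$, links of $(n-1)$--spheres in $S^{2n-1}$ are classified by their linking numbers \cite{H}. Hence our link is smoothly isotopic to the split link formed by the $\Lambda_0^j$ and $\Theta^j$, whose components lie in disjoint balls.

This isotopy carries the formal Legendrian structure of each component to one which differs from the given structure by transport around a loop of embeddings in $S^{2n-1}$. Such a loop misses a point, so it can be pushed into the ball containing that component. Thus the two links are formally isotopic. By Theorem \ref{Murphy} they are Legendrian isotopic.

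It follows that the enlarged domain is deformation equivalent to the boundary connected sum of $2k$ copies of $W$. This sum embeds in $\C^n$: take disjoint translates of the embedding of Lemma \ref{embeds}, and join them by $1$--handles along arcs of zero action (Lemma 3.1 of \cite{EM}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples} (I)]
Let $D'^{\,j}$ be the union of $A^j$ with the core of the handle attached along $\Lambda_0^j$. For $0\leq r\leq k$, let $X_r$ be obtained from $W_k$ by removing the disjoint discs
\[
D'^{\,1},\dots,D'^{\,r},\ D^{r+1},\dots,D^k .
\]
By Lemma \ref{carve} all the $X_r$ are exact fillings of one contact manifold $M$. By Lemma \ref{embedsk}, $M$ is a hypersurface of restricted contact type in $\R^{2n}$. As in Part (II), $X_0$ is Liouville homotopic to a Stein domain. The discs have codimension $n\geq3$, so $\pi_1(X_r)=\Z$. Since $X_0$ is Stein, $\pi_1(M)=\Z$ as well.

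We compute the homology of the universal cover $\tilde X_r$. The domain $W_k$ is homotopy equivalent to the wedge of a circle and $2k$ spheres of dimension $n$. So $H_{n-1}(\tilde W_k)=0$, and $H_n(\tilde W_k)$ is a free $R$--module on classes $s^j$ and $g^j$, given by the handles along $\Lambda_0^j$ and $\Gamma^j$. Intersection with the removed discs gives an exact sequence
\[
H_n(\tilde W_k)\longrightarrow R^k\longrightarrow H_{n-1}(\tilde X_r)\longrightarrow 0 .
\]
By (\ref{zero}), the classes $s^j$ have zero intersection with every $D^i$ and $D'^{\,i}$. The class $g^j$ is the sum of a core and a chain in $\tilde E$ bounded by $\Gamma^j$. Since $\partial D^i=\Lambda^i$ and $\partial A^i=\Lambda^i\sqcup\Lambda_0^i$, equation (\ref{linking}) gives, up to units,
\[
D^i\cdot g^j=0,\qquad D'^{\,i}\cdot g^j=(1-t)\,\delta_{ij}.
\]
Therefore
\begin{equation}\label{module}
H_{n-1}(\tilde X_r)\cong\big(R/(1-t)\big)^r\oplus R^{k-r}.
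\end{equation}

Let $u$ generate $H^1(X_r;\Z)$. With rational coefficients, the infinite cyclic cover has the exact sequence
\[
H_n(X_r)\xrightarrow{\ \partial\ }H_{n-1}(\tilde X_r)\xrightarrow{\ 1-t\ }H_{n-1}(\tilde X_r)\xrightarrow{\ \pi\ }H_{n-1}(X_r),
\]
and $\pi\circ\partial$ is the cap product with $\pm u$. The image of $\partial$ is the kernel of $1-t$, which by (\ref{module}) is the summand $\Q^r$. The map $\pi$ is injective on this summand. Dually, the map
\[
u\smile\ \colon H^{n-1}(X_r;\Q)\longrightarrow H^n(X_r;\Q)
\]
has rank $r$. As $H^1(X_r;\Q)$ is spanned by $u$, the number $r$ is an invariant of the graded ring $H^*(X_r;\Q)$. So these rings are pairwise non-isomorphic.
\end{proof}

\begin{rem}
We have shown only that $X_0$ is Stein; the other $X_r$ are claimed only to be exact. We do not know whether Theorem \ref{unique} remains true without (\ref{range}), that is, for simply connected hypersurfaces whose fillings have cohomology in high degrees.
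\end{rem}

\end{document}
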